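\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumption*}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{Random Harnack curves and disordered lozenge tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the free field description of lozenge tilings does not survive independent random edge weights, however weak the randomness. For every disorder of finite entropy and variance, the surface tension satisfies $\det D^2\sigma>\pi^2$ at almost every slope, and the quenched law of the winding on a large torus stays away from every discrete Gaussian. For Gamma distributed weights, the variance of the winding on the $N\times N$ torus, averaged over the magnetic field, is at least of order $\log N$. This is the order predicted in the super-rough phase, whereas for deterministic weights the same quantity is bounded. The proofs rest on an exact description of the joint law of the areas of the holes in the amoeba of the random spectral curve.
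\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Bipartite dimer models with periodic weights share one large scale description \cite{KOS06}. In every liquid phase the surface tension solves $\det D^2\sigma=\pi^2$, and the height fluctuations form a Gaussian free field whose normalization is fixed by this constant. On a torus the free field has a discrete component, the winding of the height function, which is asymptotically a discrete Gaussian \cite{BdT09,KSW16}. For uniform lozenge tilings of polygons the free field limit is now known in great generality \cite{Hua26}.

The theory of t-embeddings \cite{KLRR22,CLR1} was developed to carry this description beyond periodic weights. Chelkak, Laslier and Russkikh \cite{CLR2} obtained the same free field for arbitrary weights, provided that there are sufficiently regular perfect t-embeddings converging to a maximal surface. Berggren, Nicoletti and Russkikh \cite{BNR24} verified these hypotheses for the uniformly weighted hexagon, and t-embeddings have since been constructed for general non-degenerate weighted graphs \cite{Gal24,BLR26}. This raises the question of how far the conclusion extends. In particular, does it hold when the edge weights are independent random variables?

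Physicists predict that it does not. Disordered dimers are expected to lie in the glassy phase of Cardy and Ostlund \cite{CO82,TD90}, and simulations support this \cite{ZLH99,PRLSW12}. Three features are expected:
\begin{enumerate}
\item the surface is strictly stiffer than any periodic dimer surface;
\item the law of the thermal fluctuations depends on the sample at every scale;
\item the surface is \emph{super-rough}: the dyadic scale $r$ contributes about $\log r$ to the variance of the height, rather than a constant, for a total of $\log^2N$.
\end{enumerate}
On the rigorous side, disorder that is constant along lines is treated in \cite{BPZ25,MT25}. Duits and Van Peski \cite{DVP25} found an integrable Gamma disorder on the Aztec diamond, and analyzed its free energy and its turning points. To the best of our knowledge, none of (1)--(3) has been proved in the bulk for weights that are independent from edge to edge.

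In this work we prove (1) and (2) on the hexagonal lattice for general disorder. For Gamma weights we prove the lower bound in (3) for the winding, which is the observable that isolates the largest scale. The idea is to regard a sample on the $N\times N$ torus as a periodic dimer model with a large fundamental domain. Its amoeba has about $N^2/2$ holes, and we study their areas.

\subsection{Main results}
Let $N\ge3$. The graph $H_N$ has vertices $b(x)$ and $w(x)$ for $x\in(\Z/N\Z)^2$. The vertex $b(x)$ is joined to $w(x)$, $w(x+e_1)$ and $w(x+e_2)$ by edges of types $0$, $1$ and $2$. The edge $e$ has weight $e^{J_e}$.

A dimer cover has $Nn_1$ dimers of type $1$ and $Nn_2$ of type $2$, for some integer point $n=(n_1,n_2)$ of $N\Delta$, where $\Delta=\{s_1,s_2\ge0,\ s_1+s_2\le1\}$. We call $n$ the \emph{winding}. It records the change of height along the two cycles of the torus. Let $Z_n$ be the total weight of the covers with winding $n$, and put
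\[
Z(u)=\sum_nZ_ne^{u\cdot n},\qquad \nu_B(n)=\frac{Z_ne^{NB\cdot n}}{Z(NB)}.
\]
Thus $\nu_B$ is the quenched law of the winding in the magnetic field $B\in\R^2$. We write $\langle n\rangle_B$ for its mean, and $\P$, $\E$ for the law of the weights.

\begin{assumption*}
The $J_e$ are independent with finite variance, and their law depends only on the type of $e$. For type $2$ this law has a density with differential entropy $h>-\infty$.
\end{assumption*}

For example, all weights may be uniform on $[1-\delta,1+\delta]$, for any $\delta\in(0,1)$. The functions $B\mapsto N^{-2}\E\log Z(NB)$ are convex, uniformly Lipschitz and locally uniformly bounded. By a \emph{surface tension} $\bar\sigma:\Delta\to\R$ we mean the Legendre transform of any of their subsequential limits.

\begin{theorem}\label{thm:stiff}
Under the Assumption, every surface tension satisfies $\det D^2\bar\sigma>\pi^2$ almost everywhere in $\Delta$. More precisely,
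\begin{equation}\label{eq:szego}
\int_\Delta\log\big(\det D^2\bar\sigma(s)-\pi^2\big)\,ds\ \ge\ h-\tfrac12 .
\end{equation}
\end{theorem}

For disorder of size $\delta$ one has $h=\log\delta+O(1)$, so the geometric mean of the excess over $\pi^2$ is at least of order $\delta^2$.

A \emph{discrete Gaussian} is a probability measure $e^{\Theta(n)}$ on $\Z^2$, where $\Theta$ is a concave quadratic polynomial. Let $\sigma_N$ be the surface tension, per vertex pair, of the periodic model obtained by repeating the sample (see Section~\ref{sec:bg}). Then $B_N(s)=\nabla\sigma_N(s)$ is the field that gives the sample the slope $s$.

\begin{theorem}\label{thm:nongauss}
Under the Assumption, let $s$ be uniform in $\Delta$ and independent of the weights. For every $\eps>0$ there is $\eta>0$ such that the following holds for all large $N$. With probability at least $1-\eps$, the law $\nu_{B_N(s)}$ is at total variation distance at least $\eta$ from every discrete Gaussian.
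\end{theorem}

So no sample dependent choice of mean and covariance restores the free field prediction.

In the \emph{Gamma model} with parameter $\alpha>0$, edges of types $0$ and $1$ have weight one, and the weights of type $2$ are independent with density $t^{\alpha-1}e^{-t}/\Gamma(\alpha)$. This is the model of non-intersecting log-gamma polymers \cite{COSZ14}, here at positive density. The disorder is weak when $\alpha$ is large.

\begin{theorem}\label{thm:rough}
In the Gamma model, for every $\alpha>0$ there are $c,L>0$ such that for all large $N$,
\[
\int_{[-L,L]^2}\E\,\big|\langle n\rangle_B-\E\langle n\rangle_B\big|\,dB\ \ge\ c\sqrt{\log N}.
\]
In particular, the integral over $[-L,L]^2$ of the annealed variance of the winding is at least $c'\log N$, with $c'>0$.
\end{theorem}

By contrast, for any fixed weights the integral over $[-L,L]^2$ of the variance of $n$ under $\nu_B$ is at most $4L$. Indeed, this variance is the Laplacian of $\log Z$ at $NB$, and the partial derivatives of $\log Z$ lie in $[0,N]$.

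All three theorems come from one deterministic fact. Let $A=(A_n)$ be the areas of the $g=(N-1)(N-2)/2$ holes of the amoeba. The gauge classes of $J$ form a vector space. It has linear coordinates $(\zeta,y)$, where $\zeta$ lists the weights of the zigzag paths and $y\in\R^{2g}$ (see Section~\ref{sec:bracket}).

\begin{theorem}\label{thm:action}
For every $\zeta$, the map $y\mapsto A$ sends Lebesgue measure on $\R^{2g}$ to Lebesgue measure on $(0,\infty)^g$.
\end{theorem}

Hence the holes inherit the entropy of the weights, which gives Theorems~\ref{thm:stiff} and~\ref{thm:nongauss}. In the Gamma model the density of $A$ is explicit, and nearby holes are almost exchangeable. The mean winding essentially transports Lebesgue measure onto a measure with atoms $A_n$. The factor $\sqrt{\log N}$ is then that of the matching theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT84}.

\begin{remark}
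Theorem~\ref{thm:action} says that the areas are action variables of the integrable system of Goncharov and Kenyon \cite{GK13}. That they are coordinates on Harnack curves is due to Kenyon and Okounkov \cite{KO06}. The compatibility of the Poisson bracket with spectral data is known, see \cite{Foc15,GI22}. We include a short proof of the form we need, based on the operation that turns a t-embedding into its origami map. What is new here is the use of this structure for random weights. One-dimensional analogues are Kotani's theorem \cite{Kot84} and the description of Gibbs states of the Toda chain through their spectra \cite{Spo20}.
\end{remark}

\begin{remark}
We do not prove the $\log^2N$ law for the height at a single point, nor an upper bound matching Theorem~\ref{thm:rough}. That theorem is averaged over the field and is restricted to Gamma weights. Discrete distributions of the weights are not covered by any of our results.
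\end{remark}

\subsection{Outline}
Section~\ref{sec:bg} collects the facts on spectral curves that we use. Theorem~\ref{thm:action} is proved in Section~\ref{sec:action}, Theorems~\ref{thm:stiff} and~\ref{thm:nongauss} in Section~\ref{sec:entropy}, and Theorem~\ref{thm:rough} in Section~\ref{sec:gamma}. Constants $c,C>0$ may depend on the law of the weights, but not on $N$.

\section{Background on spectral curves}\label{sec:bg}

\subsection{Harnack curves}
For $z\in(\C^*)^2$, let $K(z)$ be the weighted adjacency matrix of $H_N$, with rows indexed by black vertices, modified as follows. For $i=1,2$, the edges of type $i$ at the vertices $b(x)$ with $x_i=N-1$ are multiplied by $z_i$. We call these edges the $i$-th \emph{cut}. Kasteleyn's sign rule gives
\begin{equation}\label{eq:sign}
P(z):=\det K(z)=\pm\sum_n(-1)^{n_1n_2}(\chi_1z_1)^{n_1}(\chi_2z_2)^{n_2}Z_n,\qquad \chi_1,\chi_2\in\{\pm1\}.
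\end{equation}
The \emph{Ronkin function} $R(u)$ is the average of $\log|P|$ over the torus $|z_i|=e^{u_i}$. It is convex. Let $\sigma$ be its Legendre transform, a continuous convex function on $N\Delta$, and put $\sigma_N(s)=N^{-2}\sigma(Ns)$.

The \emph{amoeba} is the image of the curve $\{P=0\}$ under $\operatorname{Log}z=(\log|z_1|,\log|z_2|)$. Each of the $g$ interior lattice points $n$ of $N\Delta$ corresponds to at most one bounded component of its complement, the \emph{hole} on which $\nabla R=n$. Its area is $A_n$, with $A_n=0$ if there is no such hole. The areas are gauge invariant.

A \emph{zigzag} is a cycle using only two types $i$ and $i+1$ modulo $3$. Its weight is the sum of $J_e$ over its edges of type $i$ minus the sum over those of type $i+1$. There are three families of $N$ zigzags. Their weights sum to zero, and we let $\zeta\in\R^{3N-1}$ list all but one of them. We call $\zeta$ \emph{generic} if the weights within each family are distinct. A \emph{leaf} is the set of gauge classes with a given $\zeta$.

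For a convex function $f$, the Monge--Amp\`ere measure $\MA f$ gives to each set the area of its image under the subdifferential of $f$. We rely on the following results. Part (a) is from \cite{KOS06}, building on \cite{MR01,PR04}. Parts (b) and (c) are from \cite{KO06}.

\begin{proposition}\label{prop:KO}
\begin{enumerate}
\item[(a)] The curve $\{P=0\}$ is a Harnack curve. In the interior of $N\Delta$,
\begin{equation}\label{eq:MA}
\MA\sigma=\pi^2\,ds+\sum_nA_n\delta_n .
\end{equation}
Equivalently, \eqref{eq:MA} is the image of Lebesgue measure under $\nabla R$. The term $\pi^2ds$ is the image of the amoeba.
\item[(b)] Normalize $P$ by $Z_0=1$. Its boundary coefficients are determined by $\zeta$. The whole polynomial is determined by $(\zeta,A)$, and it stays bounded when $(\zeta,A)$ does. The map $A$ is continuous, and it takes every value in $[0,\infty)^g$ on every leaf.
\item[(c)] Let $\zeta$ be generic. The curve is smooth if all $A_n$ are positive, and singular otherwise. In the smooth case it has $g$ compact real ovals, which $\operatorname{Log}$ maps bijectively onto the boundaries of the holes. Fix a white vertex $w_0$, and let $\psi_p$ span the kernel of $K(p)$ at a point $p$ of the curve. Then $\psi_p(w_0)$ has exactly one zero on each oval, and this zero is simple. The curve and these $g$ points define a bijection from the smooth part of the leaf onto the set of smooth Harnack curves with the given boundary coefficients and one marked point on each oval.
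\end{enumerate}
\end{proposition}

We also use these standard facts about convex functions on a bounded convex planar domain \cite[Chapter~2]{Fig17}.
\begin{enumerate}
\item[(M1)] $\MA$ is weakly continuous under locally uniform limits, and $\MA(f+g)\ge\MA f+\MA g$.
\item[(M2)] If $f\le g$ in an open set $U$ and $f=g$ on $\partial U$, then $\MA f(U)\ge\MA g(U)$.
\item[(M3)] If $\MA f\ge\MA g$ in $U$ and $f\le g$ on $\partial U$, then $f\le g$ in $U$.
\item[(M4)] Every finite measure $m$ equals $\MA f$ for a convex $f$ with zero boundary values and $|f|\le C\sqrt{\text{mass}(m)}$.
\end{enumerate}

\subsection{A priori estimates}
Put $\Lambda=2+N^{-2}\sum_e|J_e|$. This variable converges to a constant in $L^2$. There are at most $3^{N^2}$ dimer covers, so $R(u)\le\log Z(u)\le N^2\Lambda+\max_nu\cdot n$. Also $R(u)\ge\log Z_n+u\cdot n$ for the three vertices $n$ of $N\Delta$. Hence $|\sigma_N|\le\Lambda$. At distance at least $d$ from $\partial\Delta$, the subgradients of $\sigma_N$ therefore have norm at most $2\Lambda/d$. By \eqref{eq:MA},
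\begin{equation}\label{eq:mass}
\sum_{\dist(n/N,\partial\Delta)\ge d}A_n\le C\Lambda^2N^2/d^2 .
\end{equation}
Split the points near the boundary into dyadic layers and apply Jensen's inequality in each layer. This gives, for $0<d\le1$,
\begin{equation}\label{eq:logmass}
\sum_{\dist(n/N,\partial\Delta)\le d}\log(1+\E A_n)\le CN^2d\log(2/d).
\end{equation}

\begin{lemma}\label{lem:ronkin}
For every $L\ge1$ there is $C_L$ such that, for all weights,
\[
\int_{[-LN,LN]^2}\big(|\log Z-R|+|\nabla\log Z-\nabla R|\big)\,du\le C_LN^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:sign}, $R\le\log Z\le\log2+\max\log|P(\pm e^{u_1},\pm e^{u_2})|$, where the maximum is over the four choices of signs. Let $p$ be a polynomial in one variable of degree at most $N$, with roots $r_j$. On the circle of radius $e^t$, the maximum of $\log|p|$ exceeds its mean by at most $\sum_j\log(1+e^{-|t-\log|r_j||})$. The integral of this bound over $t\in\R$ is at most $CN$. Applying this first in $z_1$ and then in $z_2$ bounds the integral of $\log Z-R$.

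On a line parallel to an axis, $f=\log Z-R$ is a difference of convex functions with slopes in $[0,N]$, so $\int|f''|\le2N$. The gradient bound now follows from $\int|f'|\le C\int|f|+C\int|f''|$.
\end{proof}

\section{The areas of the holes as action variables}\label{sec:action}

\subsection{The Poisson bracket}\label{sec:bracket}
Let $\cX$ be the space of vectors $J$ modulo gauge transformations. Its dimension is $N^2+1$. The linear functions on $\cX$ are $J\mapsto\sum_ef_eJ_e$, where $f$ is a \emph{flow}: $\sum_{e\ni v}f_e=0$ for every vertex $v$. Let $\per f\in\R^2$ list the sums of $f$ over the two cuts.

If $e,e'$ are consecutive edges at $v$ in counterclockwise order, put $\omega_v(f,g)=f_eg_{e'}-f_{e'}g_e$. For flows this does not depend on the choice of $e$. A flow defines a closed $1$-form, constant on each dual triangle, and
\begin{equation}\label{eq:cup}
\tfrac12\sum_v\omega_v(f,g)=\int f\wedge g=\pm\det(\per f,\per g).
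\end{equation}
The bracket of \cite{GK13} is
\[
\{f,g\}=\tfrac12\sum_{w}\omega_w(f,g)-\tfrac12\sum_{b}\omega_b(f,g).
\]
Reverse the cyclic order at all black vertices. The faces of the resulting ribbon graph are the zigzags, and filling them in gives a closed surface of genus $g$. As in \eqref{eq:cup}, the bracket is the intersection form of this surface.

Consequently the zigzags lie in the kernel of the bracket, and the bracket is unimodular on integer flows modulo zigzags. We may thus complete $\zeta$ to a basis $(\zeta,y)$ of the lattice of integer flows in which $y=(y_1,\dots,y_{2g})$ is a standard symplectic basis. These are the coordinates in Theorem~\ref{thm:action}. The bracket extends to smooth functions on $\cX$ through their differentials.

\subsection{Canonical coordinates}
Suppose that $\zeta$ is generic and the curve is smooth. Let $q^n=(q_1^n,q_2^n)$ be the image under $\operatorname{Log}$ of the marked point on the oval $n$. The zero is simple, so $q^n$ is locally a smooth function on $\cX$.

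\begin{lemma}\label{lem:darboux}
We have $\{q_1^n,q_2^n\}=\pm1$, and $\{q_i^n,q_j^m\}=0$ for $n\ne m$.
\end{lemma}

\begin{proof}
Let $p$ be the marked point on the oval $n$. Write $K=K(p)$ and $\psi=\psi_p$, both real. Since the curve is smooth, $K$ has corank one. Since $\psi(w_0)=0$, the row vectors $\phi$ with $(\phi K)(w)=0$ for all $w\neq w_0$ form a two-dimensional space. For such $\phi$, define $f^\phi_{bw}=\phi(b)K(b,w)\psi(w)$. This is a flow, also at $w_0$, because $\psi(w_0)=0$.

\emph{The differentials.} Let $\phi_1$ span the left kernel of $K$, and choose $\phi_2$ with $(\phi_2K)(w_0)=1$. The vector $\per f^{\phi_1}$ is a nonzero multiple of $(z_1\partial_1P,z_2\partial_2P)$ at $p$. Let $\tau\ne0$ be tangent to the curve at $p$, in logarithmic coordinates. Then $\tau\cdot\per f^{\phi_1}=0$. Differentiating $K\psi=0$ along the curve gives $\tau\cdot\per f^{\phi_2}=-\partial_\tau\psi(w_0)$, which is nonzero because the zero is simple. So $\phi\mapsto\per f^\phi$ is invertible.

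Now vary $J$, moving $p$ so that $K\psi=0$ and $\psi(w_0)=0$ persist. Differentiating and applying $\phi$ gives
\[
\sum_ef^\phi_e\,dJ_e+\per f^\phi\cdot dq^n=0 .
\]
Hence $dq_i^n=f^\phi$ for the $\phi$ with $\per f^\phi=-e_i$.

\emph{The brackets.} Let $f=\phi K\psi$ and $g=\tilde\phi K\tilde\psi$ be two such flows, attached to marked points $p$ and $\tilde p$. Lift everything to the plane. Then $K$ is periodic, $\psi$ has multipliers $p$, and $\phi$ has multipliers $p^{-1}$, and likewise for $\tilde\psi$ and $\tilde\phi$. Exchange the white factors:
\[
f'=\phi K\tilde\psi,\qquad g'=\tilde\phi K\psi .
\]
These are flows in the plane, since $\psi$ and $\tilde\psi$ vanish at all lifts of $w_0$. Their multipliers are $\tilde p/p$ and $p/\tilde p$. Directly from the definition, $\omega_w(f',g')=\omega_w(f,g)$ and $\omega_b(f',g')=-\omega_b(f,g)$. Therefore $\{f,g\}=\int f'\wedge g'$, where the integral is over a fundamental domain.

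If $p=\tilde p$, take $\tilde\psi=\psi$. Then $f'=f$ and $g'=g$, and \eqref{eq:cup} gives the first claim. If $p\neq\tilde p$, then $f'$ has a nontrivial multiplier, so it has a primitive $F$ with the same multipliers. The form $Fg'$ is periodic, and the integral vanishes by Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
First let $\zeta$ be generic. The points of the leaf with a singular curve form a proper analytic subset, which is a null set. Off this set, Lemma~\ref{lem:darboux} gives $|\det(\partial q/\partial y)|=1$.

Parametrize the smooth curves by their interior coefficients $a=(a_m)$. Locally in $a$, parametrize the oval $n$ by $t_n\in\R/\Z$. By Proposition~\ref{prop:KO}(c), $(a,t)$ are coordinates on the smooth part of the leaf. Since $q^n$ depends only on $(a,t_n)$, the Jacobian of $q$ with respect to $(a,t)$ is
\[
\pm\det\big(\kappa_{nm}(t_n)\big)_{n,m},\qquad \kappa_{nm}=\det(\partial_{a_m}q^n,\partial_{t_n}q^n).
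\]
It never vanishes, so its sign is constant on the torus of the $t_n$. The variation of the enclosed area is $\partial A_n/\partial a_m=\int\kappa_{nm}\,dt_n$, for a suitable orientation of the oval. By multilinearity of the determinant, integrating $dy$ over $t$ gives $|\det(\partial A/\partial a)|\,da$. Since $a\mapsto A$ is a bijection onto $(0,\infty)^g$, this is $dA$.

To pass to all $\zeta$ by continuity, it suffices to show that $(\zeta,A)$ is a proper map on $\cX$. Suppose that it stays bounded along an unbounded sequence. By Proposition~\ref{prop:KO}(b), the ratios $Z_n/Z_0$ stay bounded. Rescaling the sequence gives a nonzero $J\in\cX$ with $\zeta=0$ such that $J(M):=\sum_{e\in M}J_e$ is maximized by the cover of type $0$. As $\zeta=0$, the covers of types $1$ and $2$ are also maximizers. The average of these three covers is in the relative interior of the matching polytope, so $J(M)$ is constant. Differences of covers span all flows, so $J=0$ in $\cX$, a contradiction.
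\end{proof}

\section{Entropy of the holes}\label{sec:entropy}

\subsection{The entropy bound}
\begin{lemma}\label{lem:entropy}
Let $r\ge0$ be a function on $(0,\infty)^g$ with $\int r\le1$, such that $\log r(A)$ is integrable. Then
\[
-\E\log r(A)\ge hN^2-CN\log N .
\]
\end{lemma}

\begin{proof}
The edges of types $0$ and $1$ form $N$ zigzags, which we call the rows. Choose a spanning tree made of all but one edge of each row, together with $N-1$ edges of type $2$. Its fundamental cycles form a basis of the integer flows. They are the rows, and one cycle for each of the remaining $N^2-N+1$ edges of type $2$.

Condition on the weights of all edges other than these $N^2-N+1$. We may assume that $\zeta$ consists of the rows and of a vector $\zeta'\in\R^{2N-1}$. Two bases of a lattice differ by a unimodular matrix. So $(\zeta',y)$ is a volume preserving affine image of $N^2-N+1$ independent variables, and its conditional entropy is $(N^2-N+1)h$.

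Let $\gamma$ be the centered Gaussian density on $\R^{2N-1}$ with covariance $N^2\,\mathrm{Id}$. By Theorem~\ref{thm:action}, $\gamma(\zeta')r(A)$ has integral at most one with respect to $d\zeta'dy$. Gibbs' inequality gives $-\E\log(\gamma(\zeta')r(A))\ge(N^2-N+1)h$. Finally, $-\E\log\gamma(\zeta')\le CN\log N$.
\end{proof}

\begin{corollary}\label{cor:anti}
For every family of disjoint pairs $\{n,n'\}$ of interior points and every $\eta\in(0,1)$,
\[
\sum_{\text{pairs}}\P\big(|A_n-A_{n'}|<2\eta\big)\le\frac{CN^2}{\log(1/\eta)} .
\]
\end{corollary}

\begin{proof}
We apply Lemma~\ref{lem:entropy} to a product $r$. To an unpaired point assign the exponential density with mean $1+\E A_n$. To a pair, with $a=1+\E A_n+\E A_{n'}$, assign
\[
\frac{e^{-x/a}}a\Big(\frac{e^{-x'/a}}{2a}+\frac{\mathbf 1_{|x-x'|<2\eta}}{8\eta}\Big).
\]
This pair contributes at most $C+2\log a-\P(|A_n-A_{n'}|<2\eta)\log(1/\eta)$ to $-\E\log r(A)$. Sum these bounds, and use \eqref{eq:logmass} with $d=1$.
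\end{proof}

\subsection{Proof of Theorem~\ref{thm:stiff}}
Work along a subsequence that defines $\bar\sigma$. The function $\log Z$ is $1$-Lipschitz in each $J_e$, so its variance is $O(N^2)$ by the Efron--Stein inequality. By Lemma~\ref{lem:ronkin} and the uniform Lipschitz bound, $N^{-2}R(NB)$ has the same locally uniform limit in probability as $N^{-2}\E\log Z(NB)$. Hence $\sigma_N\to\bar\sigma$ in probability, locally uniformly in the interior of $\Delta$.

The bound \eqref{eq:mass} provides uniform integrability. So by (M1) and \eqref{eq:MA}, in the interior of $\Delta$,
\[
N^{-2}\sum_n\E A_n\,\delta_{n/N}\ \longrightarrow\ m:=\MA\bar\sigma-\pi^2ds
\]
vaguely. The absolutely continuous part of $m$ has density $m'=\det D^2\bar\sigma-\pi^2$.

Apply Lemma~\ref{lem:entropy} to the product of exponential densities with means $\E A_n$. Since $g=N^2/2+O(N)$, we get
\begin{equation}\label{eq:sumlog}
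N^{-2}\sum_n\log\E A_n\ge h-\tfrac12-o(1).
\end{equation}
Let $D$ be a finite union of closed dyadic squares in the interior of $\Delta$ that contains all points at distance at least $d$ from $\partial\Delta$. Cut $D$ into dyadic squares $Q$ of side $2^{-k}$. Apply Jensen's inequality in each $Q$, and \eqref{eq:logmass} outside $D$. Then \eqref{eq:sumlog} gives
\[
\sum_Q|Q|\log\frac{m(Q)}{|Q|}\ge h-\tfrac12-Cd\log(2/d).
\]
As $k\to\infty$, the ratios $m(Q)/|Q|$ converge to $m'$ almost everywhere. They are bounded in $L^1(D)$, so the positive parts of their logarithms are uniformly integrable. By Fatou's lemma, the same lower bound holds for $\int_D\log m'$.

The function $\log^+m'$ is integrable on $\Delta$, by the argument that gave \eqref{eq:logmass}. Letting $d\to0$ proves \eqref{eq:szego}, and \eqref{eq:szego} forces $m'>0$ almost everywhere. \qed

\subsection{Proof of Theorem~\ref{thm:nongauss}}
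The idea is that a discrete Gaussian would make neighboring holes congruent.

Put $u=NB_N(s)$ and $n_0=\lfloor Ns\rfloor$. By Proposition~\ref{prop:KO}(a), given the weights, $u$ is uniform on the amoeba, which has area $\pi^2N^2/2$. Moreover $\nabla R(u)=Ns$. Given $\eps$, we can choose constants, independent of $N$, such that for large $N$ all of the following hold with probability greater than $1-\eps$.
\begin{enumerate}
\item[(i)] $\Lambda\le C_0$ and $\dist(s,\partial\Delta)\ge d$. Consequently $|u|\le LN$.
\item[(ii)] $\log Z(u)-R(u)\le C_0'$ and $|\nabla\log Z(u)-n_0|\le C_0'$.
\item[(iii)] $\log Z(u+te_i)+\log Z(u-te_i)-2\log Z(u)\le C_t$ for $i=1,2$ and all integers $t\ge1$.
\item[(iv)] $\sigma(Ns+m)-\sigma(Ns)-u\cdot m\le C_m$ for all $m\in\Z^2$ with $|m|\le dN/2$.
\item[(v)] $|A_{n_0+e_1}-A_{n_0}|\ge\eta_0$.
\end{enumerate}
Item (ii) follows from Lemma~\ref{lem:ronkin} and Markov's inequality. Items (iii) and (iv) also follow from Markov's inequality. Indeed, along a line, the integral of a second difference of a convex function is at most the squared step times the total variation of the slope. That variation is $O(N)$ in both cases, and in (iv) the second difference dominates the left side. Item (v) is Corollary~\ref{cor:anti}.

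If the theorem fails, there is a sequence of samples, with $N\to\infty$, that satisfy (i)--(v) and whose distance to the discrete Gaussians tends to zero. Let $\nu_j(m)=\nu_{B_N(s)}(n_0+m)$ be their recentered laws. By (ii) and (iii), every exponential moment of $\nu_j$ is bounded in $j$. Pass to a subsequence along which $\nu_j\to\nu$ and the signs in \eqref{eq:sign} at the points $n_0+m$ do not depend on $j$. Then
\[
z^{-n_0}P(e^{u_1}z_1,e^{u_2}z_2)/Z(u)\ \longrightarrow\ f(z)=\sum_m\pm\,\nu(m)z^m
\]
locally uniformly on $(\C^*)^2$. The logarithms of the moduli converge in $L^1_{\rm loc}$. So the Ronkin functions $R_j$ of the left sides converge locally uniformly to the Ronkin function $R_\infty$ of $f$.

The Legendre transform of $R_j$ is $\sigma_j(t)=\sigma(n_0+t)-u\cdot(n_0+t)+\log Z(u)$. By (ii) and (iv), the $\sigma_j$ are locally uniformly bounded above. Hence $R_\infty$ grows superlinearly, and $\sigma_j$ converges locally uniformly to its Legendre transform $\sigma_\infty$. Since $R_\infty(v)\le\log\sum_m\nu(m)e^{v\cdot m}$, the convex hull of the support of $\nu$ is all of $\R^2$.

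The law $\nu$ is also a limit of discrete Gaussians $e^{\Theta_j}$. Suppose that the coefficients of $\Theta_j$ were unbounded. A normalized limit would be a nonzero concave quadratic vanishing on the support of $\nu$. It would then be nonnegative on $\R^2$, hence constant, hence zero, which is absurd. So $\nu=e^\Theta$ with $\Theta$ quadratic.

Shifting the summation index and using \eqref{eq:sign}, we find
\[
f(z)=\pm e^{b}z_1f(\pm e^{a_1}z_1,\pm e^{a_2}z_2)
\]
for some real $a_1,a_2,b$. Thus $\sigma_\infty(t+e_1)-\sigma_\infty(t)$ is affine, and $\MA\sigma_\infty$ is invariant under translation by $e_1$. By \eqref{eq:MA} and (M1), $A_{n_0}$ and $A_{n_0+e_1}$ converge to the atoms of $\MA\sigma_\infty$ at $0$ and $e_1$. These atoms are equal, contradicting (v). \qed

\section{Super-roughness of the Gamma model}\label{sec:gamma}

\subsection{The law of the holes}
Consider the Gamma model, so that $Z_0=1$. Multiplying all weights of type $2$ by a constant translates the amoeba and does not change $A$. In this subsection and the next we normalize these weights to have product one. Then $|\sigma_N|\le2\Lambda$, where $\Lambda$ refers to the original weights. Put
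\[
\Pi=\sum_{n_1}Z_{(n_1,1)} .
\]
By Proposition~\ref{prop:KO}(b), $\Pi$ is a function of $(\zeta,A)$.

\begin{proposition}\label{prop:law}
Given $\zeta$, the vector $A$ has density proportional to $\Pi(\zeta,A)^{-\alpha N}$ on $(0,\infty)^g$.
\end{proposition}

\begin{proof}
Let $J_{ij}$ be the logarithmic weight of the edge of type $2$ at $b(i,j)$, and let $S_j=\sum_ie^{J_{ij}}$. A cover with $n_2=1$ has exactly one dimer of type $2$ between any two consecutive rows. Each choice of these dimers removes one black and one white vertex from every row, and so extends to a unique cover. Hence $\Pi=\prod_jS_j$.

The gauge transformations that preserve the weights of types $0$ and $1$ are the shifts $J_{ij}\mapsto J_{ij}+t_j$ with $\sum_jt_j=0$. So the normalized gauge class is the array $(J_{ij})$ modulo all shifts $t\in\R^N$. These classes fill a linear subspace of $\cX$ that is a union of leaves. For each $j$,
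\[
\int_\R\prod_i\exp\big(\alpha(J_{ij}+t)-e^{J_{ij}+t}\big)\,dt=\Gamma(\alpha N)\,e^{\alpha\sum_iJ_{ij}}S_j^{-\alpha N}.
\]
With our normalization, the density on this subspace is thus proportional to $\Pi^{-\alpha N}$. Now apply Theorem~\ref{thm:action}.
\end{proof}

We can read $\Pi$ off the Ronkin function. We have $Z_{(n_1,0)}=\binom N{n_1}$, so \eqref{eq:sign} gives
\[
\pm P(z)=(1+\chi_1z_1)^N+z_2P_1(z_1)+O(z_2^2),\qquad |P_1(-\chi_1)|=\Pi .
\]
Let $z_2\to0$ with $N$ fixed. The $N$ roots in $z_1$ are then asymptotically equally spaced on a circle of radius $(\Pi|z_2|)^{1/N}$ around $-\chi_1$. The coefficient of $z_1^N$ has modulus one. Jensen's formula and an average over $\arg z_2$ give
\begin{equation}\label{eq:tentacle}
R(0,u_2)=\big(N/\pi+o(1)\big)\,(\Pi e^{u_2})^{1/N},\qquad u_2\to-\infty .
\end{equation}

\subsection{Exchanging nearby holes}
Let $D=[\frac15,\frac25]^2\subset\Delta$ and $\ell=\lfloor N^{1/12}\rfloor$. Inside $ND$ choose $M\asymp N^2/\ell^2$ squares $Q$ of side $\ell$, such that all the squares $Q$ and $Q+\ell e_1$ have disjoint interiors. We take each $Q$ to be a union of unit cells centered at lattice points. Pair each lattice point $n\in Q$ with $n'=n+\ell e_1$.

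\begin{lemma}\label{lem:swap}
Let $A'$ be obtained from $A$ by exchanging the two entries in some of these pairs. Then
\[
\log\Pi(\zeta,A')-\log\Pi(\zeta,A)\le C\Lambda^2N(\ell/N)^{1/5}.
\]
\end{lemma}

\begin{proof}
Let $\sigma'_N$ and $R'$ correspond to $(\zeta,A')$. The functions $\sigma_N$ and $\sigma_N'$ agree on $\partial\Delta$, where they are determined by the boundary coefficients. Their Monge--Amp\`ere measures agree outside $D$. Inside $D$ they differ by moving a mass at most $C\Lambda^2$ over a distance $\ell/N$, by \eqref{eq:mass}.

Let $f$ solve (M4) for the restriction of $\MA\sigma_N'$ to $D$. By (M1) and (M3), $\sigma_N'\ge\sigma_N+f$. Convexity bounds $\sigma_N'$ above by its boundary values. So $|\sigma'_N|\le C\Lambda$, and both $\sigma_N$ and $\sigma_N'$ are $C\Lambda$-Lipschitz on a fixed neighborhood of $D$.

Let $\delta=(\ell/N)^{1/5}$, and put
\[
v=\sigma_N+\delta\big(\tfrac12|s|^2-1\big),\qquad \varphi=(v-\sigma_N')^+ .
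\]
Then $v<\sigma_N'$ on $\partial\Delta$, and $\MA v\ge\MA\sigma_N+\delta^2ds$ by (M1). Apply (M2) to $\sigma_N'$ and $v-t$ on the set $\{\varphi>t\}$, and integrate over $t>0$. This gives $\int\varphi\,d\MA v\le\int\varphi\,d\MA\sigma_N'$. Therefore
\[
\delta^2\int\varphi\,ds\le\int\varphi\,d(\MA\sigma_N'-\MA\sigma_N)\le C\Lambda^3\ell/N=C\Lambda^3\delta^5 .
\]
The Lipschitz bound gives $(\sup_D\varphi)^3\le C\Lambda^2\int\varphi\,ds$. Hence $\sigma_N-\sigma'_N\le\varphi+\delta\le C\Lambda^2\delta$ on $D$.

Since $s_2\ge\frac15$ on $D$, we have $\sigma_N\le\sigma'_N+\kappa s_2$ on $D\cup\partial\Delta$, with $\kappa=5C\Lambda^2\delta$. By (M3) applied outside $D$, this holds on all of $\Delta$. Taking Legendre transforms gives $R'(u)\le R(u_1,u_2+\kappa N)$. The lemma now follows from \eqref{eq:tentacle}.
\end{proof}

For each pair, write $A_n=\frac12(A_n+A_{n'})+\xi_nd_n$, where $d_n=\frac12|A_n-A_{n'}|$ and $\xi_n=\pm1$. Let $\mathcal F$ be generated by $\zeta$, the unordered pairs $\{A_n,A_{n'}\}$, and all the unpaired areas.

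\begin{corollary}\label{cor:signs}
Let $\tau_Q$ be the total variation distance between the law of $(\xi_n)_{n\in Q}$ given $\mathcal F$ and the law of independent fair signs. Then $M^{-1}\sum_Q\E\tau_Q\to0$.
\end{corollary}

\begin{proof}
Let $\rho=\Pi(\zeta,\cdot)^{-\alpha N}$. Given $\mathcal F$, the law of all the signs is proportional to $\rho$, by Proposition~\ref{prop:law}. Its expected relative entropy with respect to fair signs is
\[
\E\log\big(\rho(A)/\operatorname{avg}\rho(A')\big),
\]
where the average is over all exchanges. By Lemma~\ref{lem:swap}, this is at most $CN^2(\ell/N)^{1/5}$.

Relative entropy with respect to a product measure dominates the sum of the relative entropies of disjoint blocks of coordinates. The average over the squares is therefore at most $C\ell^2(\ell/N)^{1/5}\le CN^{-1/60}$. Conclude with Pinsker's inequality.
\end{proof}

\subsection{A matching estimate}
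For real numbers $(a_n)_{n\in Q}$, let $\|a\|_Q$ be the supremum of $\sum_na_n\varphi(n)$ over all $1$-Lipschitz functions $\varphi$ that vanish outside the interior of $Q$. The following is a version of the lower bound of \cite{AKT84}. Its proof follows the approach of \cite{AST19}.

\begin{lemma}\label{lem:akt}
Let $\xi_n$ be independent fair signs. Let $a_n$ and $d_n\ge0$ be deterministic, with $d_n\ge\eta$ for at least half of the points $n\in Q$. There is an absolute constant $c>0$ such that for large $\ell$,
\[
\P\big(\|a+\xi d\|_Q\ge c\,\eta\,\ell^2\sqrt{\log\ell}\,\big)\ge c .
\]
\end{lemma}

\begin{proof}
By symmetry we may take $a=0$, losing a factor $\frac12$ in probability. Let $S=\{n:d_n\ge\eta\}$. We use three standard tools \cite[Chapter~4]{LT91}: Kahane's inequality, the Paley--Zygmund inequality and the contraction principle. They reduce the claim to
\[
\E\|\xi\mathbf 1_S\|_Q\ge c\,\ell^2\sqrt{\log\ell}.
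\]

Let $\Xi$ equal $\xi_n$ on the unit cell of each $n\in S$, and zero elsewhere. For $1$-Lipschitz $\varphi$, the sum $\sum_{n\in S}\xi_n\varphi(n)$ differs from $\int\Xi\varphi$ by at most $\ell^2$. Let $v$ solve the Poisson equation on $Q$ with source $\Xi$ and zero boundary values, so that $\int\Xi\varphi=\int\nabla v\cdot\nabla\varphi$.

Let $G$ be the Green function of $Q$. At least $\ell^2/4$ cells of $S$ are at distance at least $\ell/20$ from $\partial Q$, and $G\ge c\log\ell$ for two points of such a cell. Hence $\E\int|\nabla v|^2\ge c\,\ell^2\log\ell$. Also $|\nabla_xG(x,x')|\le C/|x-x'|$, so $\E|\nabla v(x)|^2\le C\log\ell$. By Khintchine's inequality, $\E\int|\nabla v|^4\le C\ell^2\log^2\ell$.

By Lipschitz truncation \cite{AF88}, for each $\lambda>0$ there is a $C\lambda$-Lipschitz function $\varphi$, vanishing on $\partial Q$, with $|\{\varphi\ne v\}|\le C\lambda^{-4}\int|\nabla v|^4$. H\"older's inequality then gives
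\[
\int\nabla v\cdot\nabla\varphi\ge\int|\nabla v|^2-C\lambda^{-2}\int|\nabla v|^4 .
\]
Take $\lambda$ to be a large constant times $\sqrt{\log\ell}$, take expectations, and divide by $C\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rough}}
Take two independent samples of the Gamma model, and mark the second with a tilde. Put
\[
X=\sum_Q\|A-\tilde A\|_Q .
\]
By Corollary~\ref{cor:anti}, we can fix $\eta>0$ such that, in expectation, at least half of the squares $Q$ have $d_n\ge\eta$ at half of their points or more. This property of $Q$ is $\mathcal F$-measurable. Given $\mathcal F$ and the second sample, we have $A_n-\tilde A_n=a_n+\xi_nd_n$ on $Q$, with $a_n$ and $d_n$ fixed. Corollary~\ref{cor:signs} and Lemma~\ref{lem:akt} therefore give
\begin{equation}\label{eq:EX}
\E X\ge cM\ell^2\sqrt{\log\ell}\ge c'N^2\sqrt{\log N}.
\end{equation}

Choose a constant $\Lambda_0$ such that the event $\mathcal G=\{\Lambda,\tilde\Lambda\le\Lambda_0\}$ has probability $1-O(N^{-2})$. By \eqref{eq:mass}, $X\le C\ell N^2(\Lambda^2+\tilde\Lambda^2)$. Since $\E\Lambda^4\le C$, we get $\E[X\mathbf 1_{\mathcal G^c}]\le C\ell N$. So \eqref{eq:EX} also holds for $\E[X\mathbf 1_{\mathcal G}]$, with a smaller constant.

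Now let $R$ and $\tilde R$ be the Ronkin functions of the original, unnormalized weights. Let $\varphi$ be the sum of the optimal test functions of the squares $Q$. It is $1$-Lipschitz and supported in $ND$. The absolutely continuous parts of \eqref{eq:MA} are the same for the two samples, so
\[
X=\sum_n\varphi(n)(A_n-\tilde A_n)=\int_{\R^2}\big[\varphi(\nabla R(u))-\varphi(\nabla\tilde R(u))\big]\,du .
\]
On $\mathcal G$, the bound on the subgradients of $\sigma_N$ shows that the integrand vanishes outside $[-LN,LN]^2$, for some $L=L(\Lambda_0)$. By Lemma~\ref{lem:ronkin}, on $\mathcal G$,
\[
X\le\int_{[-LN,LN]^2}|\nabla R-\nabla\tilde R|\,du
\le\int_{[-LN,LN]^2}|\nabla\log Z-\nabla\log\tilde Z|\,du+CN^2 .
\]
We have $\nabla\log Z(NB)=\langle n\rangle_B$ and $du=N^2dB$. Moreover $\E|Y-\tilde Y|\le2\,\E|Y-\E Y|$ for two independent copies of a random vector $Y$. Together with \eqref{eq:EX}, this proves the first claim. The bound on the annealed variance follows by the Cauchy--Schwarz inequality. \qed

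\end{document}
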